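\documentclass[11pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb}

\newcommand{\EE}{\mbox{\bf E}\,}
\newcommand{\PP}{\mbox{\bf P}\,}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\BB}{{\cal B}}
\newcommand{\no}{\noindent}
\def\sem{\setminus}
\DeclareMathOperator{\ccap}{cap}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\bf The Backbone of\\ Diffusion-Limited Aggregation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract} We use a local rewiring of the growth history to study the tree formed by (edge) diffusion-limited aggregation on $\Z^d$, $d\ge 2$. We prove that the number of descendants of a typical particle is tight, so that every local limit of the tree has one end. The particles with infinitely many descendants have density zero in the infinite cluster along most radii, and in the plane they are almost surely a vanishing fraction of the first $n$ particles.
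\end{abstract}

\section{Introduction}
Diffusion-limited aggregation (DLA) was introduced by Witten and Sander (\cite{WS}). A seed is placed at the origin, and random walks come from infinity one at a time and stick to the cluster. We work with the edge version of the model (cf.\ \cite{Amir}, \cite{MPZ}). Each walk runs until it hits the cluster, and its last vacant site is added, together with its last edge. So every particle has a parent, and the cluster $A_n$ after $n$ steps is the vertex set of a tree $T_n$. The particles that eventually have infinitely many descendants form the backbone $\BB$.

Few properties of DLA on $\Z^d$ have been proved. Kesten (\cite{K1}, \cite{K2}) gave upper bounds for the radius of $A_n$, such as $O(n^{2/3})$ in the plane. Eberz-Wagner (\cite{EW}) proved that the planar cluster develops infinitely many holes. See \cite{DJ} for recent work on the boundary, the vacancies and the shape of the cluster.

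Simulations show a few main arms that carry a great number of short twigs. For example, the planar skeleton measured in \cite{SHOS} has a roughly constant number of branches. So one expects the long lines of descent to contain a negligible part of the mass. To our knowledge this has not been proved in any dimension $d\ge 2$. Kesten's bound says that a single line is negligible. It does not exclude a cluster made of many long lines growing side by side, like the hairs of a brush.

Related questions have been answered for other models. Amir (\cite{Amir}) studied the ends of the tree for long-range DLA on $\Z$. For the version of DLA on a regular tree in \cite{BPP}, the height grows linearly, so one line of descent does contain a positive fraction of the mass. For the Eden model and the Hastings--Levitov model grown from an infinite line, all trees are finite (\cite{AP}, \cite{BPT}). Those proofs use translation invariance, together with first passage percolation or with conformal maps. None of these tools is available for DLA grown from a seed.

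\vskip 3mm

In this paper we prove that the long lines are negligible in every dimension $d\ge 2$. Let $\alpha=1/(15d)$. We show that, for all $n\ge 1$ and $j\ge 2$,
\begin{equation}
\EE\big|\{x\in A_n: x\mbox{ has at least $j$ descendants in }T_n\}\big|\le Cn(\log j)^{-\alpha}.\label{intro}
\end{equation}
So every local limit of $T_n$, seen from a uniformly chosen particle, has exactly one end. We prove a similar bound for the proportion of backbone particles in a large cube. When $d=2$, we prove that almost surely $|\BB\cap A_n|=O(n(\log n)^{-\alpha})$.

For the proof, we divide $\Z^d$ into boxes of a large side $\rho$. A set with one site in each box has small harmonic measure. Kesten's path counting method then shows that the boxes crossed by a single long line contribute little.

The main step deals with a box $Q$ from which two long lines come out. We erase all walks that entered $Q$ after the cluster first reached $Q$. This deprives some later particles of their ancestors. Each such particle lands on a site that is still vacant, and is accessible from infinity, just before it arrives. So we can send extra walks through that site, and let them rebuild its ancestry. Inside $Q$ we are free to lead all rebuilt lines to a single particle. Every other walk sticks exactly as before, and the two long lines now meet at a fork in $Q$. The cost of this operation depends only on $\rho$. Since a tree has few forks between long lines, such boxes are rare.

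Creating forks by a local change and then counting them is the method of Burton and Keane (\cite{BK}). A related argument for geodesics is due to Licea and Newman (\cite{LN}). The difficulty for DLA is that a local change of the cluster usually changes its whole future. The rewiring described above is designed to avoid this.

\vskip 3mm

Section \ref{prelim} collects notation and standard facts. In Section \ref{tree} we define the model and state the theorems. Section \ref{chains} treats the boxes crossed by one line, and Section \ref{rewire} contains the rewiring. In the last section we prove the theorems and derive two corollaries. For background on random walks and Poisson processes, see \cite{LL} and \cite{LP}.

\section{Preliminary}\label{prelim}
\subsection{Some notation}
Fix $d\ge 2$. We use $c,C,C_0,C_1$ for positive constants that depend only on $d$. The values of $c$ and $C$ may change from line to line. Let $B(x;r)=\{y\in\Z^d:|y-x|\le r\}$ and $\Lambda_r=[-r,r]^d\cap\Z^d$.

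The letter $\rho$ always denotes an integer larger than a suitable constant. A \emph{box} is a set $\rho v+\{0,\dots,\rho-1\}^d$ with $v\in\Z^d$. For $U\subset\Z^d$, let $U^+=\bigcup_{x\in U}B(x;4\rho)$.

In a rooted tree, every vertex counts as its own ancestor and descendant. A path is \emph{descending} if each vertex is the parent of the next one. A set of vertices is a \emph{chain} if, of any two of its elements, one is an ancestor of the other. For $k\in\N\cup\{\infty\}$, a \emph{$k$-path} is a descending path with $k$ vertices. A \emph{$k$-fork} is a vertex with two children each of which starts a $k$-path.

\begin{Lemma} If $F$ is a finite set of $k$-forks, then there are $|F|$ disjoint $k$-paths, each of which starts at a child of a vertex of $F$.\label{forks}
\end{Lemma}
{\bf Proof.} For each vertex of $F$ choose two children that start $k$-paths. Call a chosen child free if it has no descendant in $F$. To every other chosen child assign a nearest descendant in $F$.

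This assignment is injective. Indeed, suppose $y\ne y'$ are both assigned $z$. We may assume that $y$ is an ancestor of $y'$. Then the parent of $y'$ is a descendant of $y$ in $F$ that is nearer than $z$, which is impossible.

So at least $|F|$ chosen children are free. A free child is not an ancestor of any other chosen child, since the parent of the latter lies in $F$. Thus the paths started at the free children are disjoint. $\Box$

\subsection{Random walk estimates}\label{RW}
Let $G_D$ be the Green function of simple random walk killed on leaving $D$. We use the following standard facts (cf.\ Chapters 4 and 6 of \cite{LL}).
\begin{itemize}
\item[(a)] Let $d\ge 3$. Then $G_{\Z^d}(y,z)\le C(1+|y-z|)^{2-d}$, and $G_{B(x;4\rho)}(y,z)\ge c\rho^{2-d}$ for $y,z\in B(x;2\rho)$. Every finite set $K$ has capacity $\ccap(K)\ge c|K|^{1-2/d}$.
\item[(b)] Let $d=2$. Then $G_{B(x;4\rho)}(y,z)\le C$ if $|y-z|\ge\rho$. With probability at least $c$, a walk started in $B(x;2\rho)$ makes a loop in $B(x;\rho)$ around $B(x;\rho/2)$ before it leaves $B(x;4\rho)$.
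\item[(c)] (Beurling estimate, \cite{K2}.) Let $d=2$, and let $\gamma$ be a path from a neighbor of $x$ to the complement of $B(x;\rho)$. A walk from $x$ leaves $B(x;\rho/2)$ before hitting $\gamma$ with probability at most $C\rho^{-1/2}$.
\item[(d)] A walk started in $B(a;d\rho)$ hits $a$ before leaving $B(a;2d\rho)$ with probability at least $c\rho^{1-d}$.
\end{itemize}

\subsection{Poisson process of paths}\label{poisson}
Let $W$ be the space of nearest neighbor paths $w:\Z\to\Z^d$ with $|w(i)|\to\infty$ as $i\to-\infty$, taken modulo time shifts. For a finite nonempty set $K$, let $e_K$ be its harmonic measure from infinity if $d=2$, and its equilibrium measure if $d\ge 3$. If $K\subset K'$, then a walk with initial measure $e_{K'}$ enters $K$ according to $e_K$.

This consistency gives a $\sigma$-finite measure $\mu$ on $W$ with the following property. \emph{On the set of paths that meet $K$, the part of the path from its first visit to $K$ onwards is a simple random walk with initial measure $e_K$.} For $d=2$, $\mu$ is the law of the walk from infinity. For $d\ge 3$, it is the intensity measure of random interlacements (\cite{Sz}).

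Let $\Pi$ be a Poisson process on $(0,\infty)\times W$ with intensity $\nu=dt\times\mu$, and let $({\cal F}_t)$ be its filtration. We will need two facts about $\Pi$.

The first is the time-change theorem for counting processes (\cite{Br}). Let $\tau$ be a stopping time, and let $(Z_t)$ be a predictable family of subsets of $W$ with $\mu(Z_t)$ locally bounded. On $\{\tau<\infty\}$, after enlarging the probability space, there is a Poisson process $P$ of rate $1$, independent of ${\cal F}_\tau$, such that
\begin{equation}
\big|\{(s,w)\in\Pi:\tau<s\le t,\ w\in Z_s\}\big|=P\Big(\int_\tau^t\mu(Z_s)\,ds\Big),\quad t\ge\tau.\label{clock}
\end{equation}

The second is the multivariate Mecke formula (Theorem 4.4 in \cite{LP}). Let $\nu^*$ be the measure on finite subsets of $(0,\infty)\times W$ that equals $\nu^{\otimes j}/j!$ on the sets with $j$ points, $j\ge 0$. Equivalently, it equals $\nu^{\otimes j}$ on the $j$-tuples arranged by increasing time. Then for any measurable $f\ge 0$,
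\begin{equation}
\EE\sum_{D\subset\Pi,\,|D|<\infty}f(D,\Pi\sem D)=\EE\int f(D,\Pi)\,\nu^*(dD).\label{mecke}
\end{equation}

\section{The DLA Tree}\label{tree}
\subsection{Definition and results}
Let $A\subset\Z^d$ be finite and nonempty. Start a simple random walk from $z$, condition it to hit $A$, and record the step $(x,y)$ by which it first enters $A$. As $|z|\to\infty$, the law of this step converges to a probability measure $H_A(x,y)$. Let $H_A(x)=\sum_yH_A(x,y)$ and $H_A(X)=\sum_{x\in X}H_A(x)$.

Let $A_0=\{0\}$. Given the first $n$ steps, choose $(x,y)$ according to $H_{A_n}$. Let $A_{n+1}=A_n\cup\{x\}$, and call $y$ the parent of $x$. This defines trees $T_n$ with vertex sets $A_n$ and root $0$. Let $T_\infty$ and $A_\infty$ be their unions. The \emph{backbone} $\BB$ is the set of vertices with infinitely many descendants in $T_\infty$. By K\"onig's lemma, these are the vertices that start an $\infty$-path.

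Recall that $\alpha=1/(15d)$. The following three theorems will be proved in Section \ref{proofs}.

\begin{Theorem} Let $d\ge 2$, $n\ge 1$ and $j\ge 2$. The expected number of vertices with at least $j$ descendants in $T_n$ is at most $Cn(\log j)^{-\alpha}$.\label{main}
\end{Theorem}

\begin{Theorem} Let $d\ge 2$. For every integer $R\ge 2$,
$$\EE|\BB\cap\Lambda_R|\le C(\log R)^{-\alpha}\,\EE|A_\infty\cap\Lambda_{R+\sqrt R}|.$$\label{space}
\end{Theorem}

\begin{Theorem} Let $d=2$. Almost surely, $|\BB\cap A_n|\le Cn(\log n)^{-\alpha}$ for all large $n$.\label{plane}
\end{Theorem}

\subsection{Continuous time}
We may build the model from $\Pi$. Let $A(0)=\{0\}$. Suppose $(t,w)\in\Pi$, and $w$ first enters $A(t-)$ by the step $(x,y)$. Then we add $x$, with parent $y$. We say that $(t,w)$ \emph{deposits} $x$, and that $x$ is \emph{born} at time $t$. If $w$ misses $A(t-)$, nothing happens.

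The rate of births is the total mass of $e_{A(t-)}$, which lies between $c$ and $C|A(t-)|$. So there are infinitely many births, and only finitely many in any bounded time interval. Applying the defining property of $\mu$ to a set that contains $A(t-)$ and its neighbors, we see that the successive trees have the law of $(T_n)$.

The same rule applies to other configurations of points in $(0,\infty)\times W$. We call the result the \emph{history} of the configuration.

\section{Growth along Chains}\label{chains}
\subsection{Harmonic measure of a sparse set}
\begin{Lemma} Suppose $A$ is finite and connected, and $|A|>(2\rho+1)^d$. If $X\subset U$ has at most one site in each box, then $H_A(X)\le C_1\rho^{-1/3}H_A(U^+)$.\label{sparse}
\end{Lemma}
{\bf Proof.} Each site lies in at most $C$ of the balls $B(x;4\rho)$, $x\in X$. So it suffices to prove that
\begin{equation}H_A(x)\le C\rho^{-1/3}H_A(B(x;4\rho)).\label{one}\end{equation}
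We may assume that $x\notin A$ and that $x$ has a neighbor in $A$. Since $A\not\subset B(x;\rho)$, there is a path $\gamma\subset A\cap B(x;\rho+1)$ from this neighbor to the complement of $B(x;\rho)$. It has at least $\rho$ vertices.

Suppose $z\notin A$ and $2\rho-1<|z-x|\le 2\rho$. Run a walk from $z$ until it leaves $B(x;4\rho)$. Let $p(z)$ be the probability that it visits $x$ before hitting $A$, and let $q(z)$ be the probability that it hits $A$.

If $d\ge 3$, then (a) and the last exit decomposition give
$$p(z)\le C\rho^{2-d},\qquad q(z)\ge c\rho^{2-d}\ccap(\gamma)\ge c\rho^{2-d}\rho^{1/3}.$$
If $d=2$, then $q(z)\ge c$, because the loop in (b) meets $\gamma$. With $D=B(x;4\rho)\sem\gamma$, we also have $p(z)\le G_D(z,x)=G_D(x,z)$. Stopping the walk from $x$ when it leaves $B(x;\rho/2)$, and using (b) and (c), we get $p(z)\le C\rho^{-1/2}$. In both cases, $p(z)\le C\rho^{-1/3}q(z)$.

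Now run an unconditioned walk from a distant point. Consider its successive excursions, each of which begins when the walk enters $B(x;2\rho)$ and ends when it next leaves $B(x;4\rho)$. Suppose an excursion begins at $z$, and $A$ has not yet been hit. During this excursion the walk deposits $x$ with probability at most $p(z)$, and deposits some site of $B(x;4\rho)$ with probability at least $q(z)$. Sum over the excursions, divide by the probability of hitting $A$, and let the starting point tend to infinity. This gives (\ref{one}). $\Box$

\subsection{Counting lists}
The next proposition is a variant of the path counting in \cite{K1}. A \emph{list} is a finite sequence of distinct sites. A box is \emph{ordered} for a list if the terms of the list in that box all belong to $A_\infty$, and are born in the order in which they are listed.

\begin{Proposition} There is a constant $C_0\ge 4$ such that the following holds. Let $U\subset\Z^d$, let $m\ge\rho^{d+1}$ be an integer, and let $s_0=C_0\rho^{-1/3}m$. For each integer $s\ge s_0$, let ${\cal L}_s$ be a deterministic family of at most $(4d)^{2s}$ lists of length $s$ in $U$. Say that a term of a list is counted if it lies in an ordered box and is one of the first $m$ vertices born in $U^+$. Then with probability at least $1-2e^{-s_0}$, every list in $\bigcup_s{\cal L}_s$ has fewer than half of its terms counted.\label{lists}
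\end{Proposition}
{\bf Proof.} Fix a list in ${\cal L}_s$. Let $X_i$ be the set that contains, for each box, the first term of the list in that box which is not in $A_i$, if there is one. Call step $i+1$ a success if $|A_i|>(2\rho+1)^d$ and the new vertex lies in $X_i$.

By Lemma \ref{sparse}, given the past and given that the new vertex lies in $U^+$, a success has probability at most $C_1\rho^{-1/3}$. So the number of successes among the first $m$ vertices born in $U^+$ is dominated by a binomial variable with parameters $m$ and $C_1\rho^{-1/3}$.

Every counted term gives a success, except for at most $(3\rho)^d$ terms that are born too early. We have $(3\rho)^d\le\rho^{-1/3}m\le s/4$. So if half of the terms are counted, there are at least $s/4$ successes. By the Chernoff bound, this has probability at most
$$\big(4eC_1\rho^{-1/3}m/s\big)^{s/4}\le(4eC_1/C_0)^{s/4}.$$
Choose $C_0$ such that $(4d)^2(4eC_1/C_0)^{1/4}\le e^{-1}$, and sum over the lists and over $s\ge s_0$. $\Box$

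\vskip 3mm

For $S\subset A_\infty$, let $Z(S)$ be the number of boxes $Q$ such that $S\cap Q$ is not a chain in $T_\infty$.

\begin{Corollary} Let $n\ge\rho^{d+1}$. With probability at least $1-2\exp(-\rho^{-1/3}n)$, every set $S\subset A_n$ that contains the ancestors of its elements satisfies
$$|S|\le 2C_0\rho^{-1/3}n+2\rho^dZ(S).$$\label{subtree}
\end{Corollary}
{\bf Proof.} List $S$ in depth-first order, and let $s=|S|$. The list is determined by a lattice walk of length $2(s-1)$ from $0$. So there are at most $(2d)^{2s}$ such lists. Ancestors come before their descendants in the list, so a box is ordered whenever $S$ meets it in a chain. If $s>2\rho^dZ(S)$, at least half of the terms lie in such boxes. Now apply Proposition \ref{lists} with $U=\Z^d$ and $m=n+1$. $\Box$

\section{Rewiring inside a Box}\label{rewire}
Throughout this section we fix a box $Q$, and set
$$\lambda=\rho^{2d},\qquad M=4\lambda,\qquad\delta=e^{-2\rho}.$$
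A \emph{$k$-exit} of $Q$ in $T_N$ is a vertex whose parent lies in $Q$, and which starts a $k$-path in $T_N$ that is disjoint from $Q$. We will prove the following proposition. Here infinite values of $k$ and $N$ are not changed by adding a finite number.

\begin{Proposition} For any $n,N,k\in\N\cup\{\infty\}$ with $k>M$,
\begin{align*}
&\PP[Q\mbox{ meets }A_n\mbox{ and has two $k$-exits in }T_N]\\
&\qquad\le e^{-\rho}\,\PP[Q\mbox{ meets }A_n]+e^{C\rho^{4d}}\,\PP[Q\mbox{ contains a $(k-M)$-fork of }T_{N+2M}].
\end{align*}\label{key}
\end{Proposition}

\subsection{Visitors and anchors}
Let $\sigma$ be the first time at which $A(t)$ meets $Q$, and suppose $\sigma<\infty$. Let $a$ be the only site of $A(\sigma)\cap Q$. For $t>\sigma$, let $V_t$ be the set of paths that meet $A(t-)\cup Q$, and do so first at a site of $Q\sem A(t-)$. A point $(t,w)\in\Pi$ is a \emph{visitor} if $t>\sigma$ and $w\in V_t$. A visitor may deposit a site far from $Q$, and when $d\ge 3$ it may deposit nothing.

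The vertices deposited by visitors are called \emph{lost}, and the other vertices of $T_\infty$ are called \emph{kept}. Note that $a$ is the only kept vertex in $Q$. An \emph{anchor} is a kept vertex whose parent is lost. So the anchors lie outside $Q$.

Let $\tau_0=\sigma$, and let $\tau_1<\tau_2<\cdots$ be the times at which a visitor arrives or an anchor is born. These are stopping times. If an anchor $u$ is born at $\tau_{i+1}$, we call $J_u=(\tau_i,\tau_{i+1})$ its \emph{window}. Different anchors have disjoint windows. All ancestors of $u$ other than $u$ are born at or before the start of $J_u$.

For $u\notin Q$, let $Y_t(u)$ be the set of paths whose first visit to $A(t-)\cup Q\cup\{u\}$ is at $u$.

\begin{Definition} A configuration with $\sigma<\infty$ is called regular if it has at most $M$ visitors,
\begin{equation}\int_\sigma^\infty\mu(V_t)\,dt\le\lambda,\label{reg1}\end{equation}
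and for every anchor $u$,
\begin{equation}\int_{J_u}\mu(Y_t(u))\,dt\ge\delta.\label{reg2}\end{equation}
\end{Definition}

\begin{Lemma} On $\{\sigma<\infty\}$ we have $\PP[\Pi\mbox{ is not regular}\mid{\cal F}_\sigma]\le e^{-\rho}$.\label{regular}
\end{Lemma}
{\bf Proof.} All probabilities below are conditional on ${\cal F}_\sigma$. After reaching $Q$, a path in $V_t$ continues as a simple random walk. If it then hits $a$ before leaving $B(a;2d\rho)$, it deposits a site of this ball. So by (d), the rate of births in the ball is at least $c\rho^{1-d}\mu(V_t)$.

There are at most $C\rho^d$ such births. If (\ref{reg1}) fails, the Poisson process that counts them in (\ref{clock}) has at most $C\rho^d$ points up to time $c\rho^{d+1}$. This has probability at most $\exp(-c\rho^{d+1})$. Applying (\ref{clock}) to $(V_t)$, we also find that
$$\PP[\mbox{(\ref{reg1}) holds and there are more than $M$ visitors}]\le\PP[P(\lambda)>4\lambda]\le e^{-\lambda}.$$

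Suppose there are at most $M$ visitors. Then there are at most $2dM$ anchors, and so at most $(2d+1)M$ times $\tau_1,\tau_2,\dots$. Suppose an anchor $u$ is born at $\tau_{i+1}$. Then $u$ is one of the at most $2dM$ neighbors of the lost vertices born by time $\tau_i$. The point that deposits $u$ is not a visitor, so its path lies in $Y_{\tau_{i+1}}(u)$.

For fixed $i$ and $u$, apply (\ref{clock}) to $(Y_t(u))$ and $\tau_i$. Given ${\cal F}_{\tau_i}$, the probability that a point falls in $Y_t(u)$ before $\int_{\tau_i}^t\mu(Y_s(u))ds$ reaches $\delta$ is at most $\delta$. So the probability that there are at most $M$ visitors and (\ref{reg2}) fails is at most $CM^2\delta$. For large $\rho$, the sum of the three bounds is at most $e^{-\rho}$. $\Box$

\subsection{The new history}
Fix a regular configuration $\pi$, and let $D(\pi)$ be its set of visitors. In this subsection $A(t)$, $Y_t(u)$, $J_u$ and the words lost, kept and anchor always refer to $\pi$. We will remove $D(\pi)$ and insert a finite set of new points.

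We first choose the sites to be \emph{rebuilt}. Treat the anchors in the order of their births. Suppose the current anchor is $u$, and let $\Gamma$ be the set of sites rebuilt for the earlier anchors. Define a path $u=u_0,u_1,\dots,u_{b+1}$, $b\ge 0$, as follows.
\begin{itemize}
\item[(i)] Starting with the parent $u_1$ of $u$, follow the ancestors of $u$ until reaching a vertex that is kept, or lies in $\Gamma$, or lies in $Q$.
\item[(ii)] If this vertex lies in $Q\sem(\Gamma\cup\{a\})$, continue along a shortest path in $Q$ towards $a$, chosen by some fixed rule, until reaching $\Gamma\cup\{a\}$.
\end{itemize}
This path is simple. Its last vertex $u_{b+1}$ either lies in $\Gamma$, or is a kept vertex born by the start of $J_u$. The sites $u_1,\dots,u_b$ are neither kept nor in $\Gamma$, and we declare them rebuilt for $u$. Every rebuilt site is lost or lies in $Q$. So there are at most $M+\rho^d\le 2M$ of them in total. From (i) we also have:
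\begin{equation}
\mbox{a site outside $Q$ that is rebuilt for $u$ is lost, and is born in $\pi$ by the start of $J_u$.}\label{early}
\end{equation}

For the anchor $u$ we insert $b$ points $(t_1,w_1),\dots,(t_b,w_b)$, with $t_1<\cdots<t_b$ in $J_u$. We require that $w_i\in Y_{t_i}(u)$, and that right after its first visit to $u$, the path $w_i$ steps through $u_1,\dots,u_{b+2-i}$. Let ${\cal I}(\pi)$ be the family of all finite sets obtained by making such a choice for every anchor.

Each inserted path has at most $2M+1$ prescribed steps. So from (\ref{reg2}), the choices for $u$ have measure at least $\delta^b(2d)^{-(2M+1)b}/b!$. Since the windows are disjoint,
\begin{equation}
\nu^*({\cal I}(\pi))\ge\frac{\delta^{2M}(2d)^{-2M(2M+1)}}{(2M)!}\ge e^{-C\rho^{4d}}.\label{insert}
\end{equation}
Here and below we discard the null set of choices in which a new time coincides with the time of an existing point.

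\begin{Lemma} Let $I\in{\cal I}(\pi)$ and $\pi'=(\pi\sem D(\pi))\cup I$. In the history of $\pi'$, every point of $\pi\sem D(\pi)$ has the same effect as in the history of $\pi$. The $i$-th point inserted for $u$ deposits $u_{b+1-i}$, with parent $u_{b+2-i}$.\label{history}
\end{Lemma}
{\bf Proof.} The two histories agree up to time $\sigma$. We proceed by induction over the later points. This is legitimate, since in a bounded time interval only finitely many paths meet a given finite set.

Suppose the claim holds before time $t>\sigma$, and let $A'(t-)$ be the new cluster. It consists of the kept vertices born before $t$ and the sites rebuilt so far. From (\ref{early}),
\begin{equation}A'(t-)\subset A(t-)\cup Q.\label{inside}\end{equation}

Let $(t,w)\in\pi\sem D(\pi)$. If $w$ misses $A(t-)$, then it also misses $Q$, because it is not a visitor. So it misses $A'(t-)$. Otherwise let $(x,y)$ be the step by which $w$ first enters $A(t-)$. Before reaching $y$ the path avoids $A(t-)\cup Q$, and so it avoids $A'(t-)$. If $y$ is kept, then $y\in A'(t-)$. If $y$ is lost, then $x$ is an anchor, and $y$ has been rebuilt in $J_x$ or in an earlier window. In both cases $(t,w)$ deposits $x$ with parent $y$.

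Now let $(t,w)$ be the $i$-th point inserted for $u$. Since $w\in Y_t(u)$ and $u\notin A(t-)\cup Q$, it follows from (\ref{inside}) that $w$ reaches $u$ without meeting $A'(t-)$. It then passes through $u_1,\dots,u_{b+1-i}$, which are neither kept nor rebuilt yet. Its next step is to $u_{b+2-i}$, which lies in $A'(t-)$. $\Box$

\begin{Lemma} Suppose that in the history of $\pi$ the box $Q$ has two $k$-exits in $T_N$, where $k>M$. Then in the history of $\pi'$ it contains a $(k-M)$-fork of $T_{N+2M}$.\label{newfork}
\end{Lemma}
{\bf Proof.} By Lemma \ref{history}, every vertex of the new tree outside $Q$ has the same parent as before. Every vertex of the new tree in $Q\sem\{a\}$ has its parent in $Q$.

Let $y_1,y_2,\dots$ be a $k$-path of the old $T_N$ that avoids $Q$ and starts at a $k$-exit. At most $M$ of its vertices are lost. If $y_i$ is kept, then it belongs to the new $T_{N+2M}$, since at most $2M$ points were inserted. Following parents from $y_i$, we see that $y_1,\dots,y_i$ is a descending path of this tree, and that the parent of $y_1$ still lies in $Q$. We may take $i\ge k-M$ if $k<\infty$, and $i$ arbitrarily large if $k=\infty$.

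So $Q$ has two $(k-M)$-exits in the new $T_{N+2M}$. Their parents descend from $a$ along paths in $Q$. Thus the most recent common ancestor of the two exits lies in $Q$, and it is a $(k-M)$-fork. $\Box$

\subsection{Comparison of probabilities}
It remains to bound the measure of the configurations that lead to a given $\pi'$. Let $\cal G$ be the set of regular configurations for which $Q$ has two $k$-exits in $T_N$. For a configuration $\xi$ and finite sets $D$ and $I$, let $f(D,I,\xi)$ be the indicator of the conditions
$$\xi\cup D\in{\cal G},\qquad D(\xi\cup D)=D,\qquad I\in{\cal I}(\xi\cup D).$$

\begin{Lemma} For almost every configuration $\pi'$,
$$\sum_{I\subset\pi',\,|I|<\infty}\int f(D,I,\pi'\sem I)\,\nu^*(dD)\le(M+1)\lambda^M.$$\label{delete}
\end{Lemma}
{\bf Proof.} Fix $\pi'$ and its history. We may assume that its time $\sigma$ is finite. For a finite set $D$ of points later than $\sigma$, define the \emph{$D$-run} as follows. Apply the aggregation rule to the points of $\pi'\cup D$ in the order of time, with one exception. A point of $\pi'$ later than $\sigma$ is skipped if the site that it deposits \emph{in the history of $\pi'$} lies in $Q$, or has already been deposited in the $D$-run by a point of $D$. Before time $t$, the $D$-run depends on $D$ only through the points of $D$ earlier than $t$.

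Suppose $f(D,I,\pi'\sem I)=1$, and let $\pi=(\pi'\sem I)\cup D$. Then $\pi$ and $\pi'$ have the same $\sigma$. We claim that the $D$-run skips exactly the points of $I$, and so coincides with the history of $\pi$.

Assume that this is true before time $t$. Then the sites deposited so far by points of $D$ are the lost vertices of $\pi$ born before $t$. By Lemma \ref{history}, a point of $\pi'\sem I$ at time $t>\sigma$ deposits either nothing or a kept vertex outside $Q$ in the history of $\pi'$. So it is not skipped. A point of $I$ at time $t$ deposits a rebuilt site, and so it is skipped by (\ref{early}). The claim follows by induction.

In particular, for each $D$ at most one $I$ contributes to the sum. Suppose $D$ contributes, and let $z_1,\dots,z_j$ be its points in the order of time. Then $j\le M$. Each $z_i$ is a visitor of $\pi$, and $\pi$ satisfies (\ref{reg1}). So $z_i$ belongs to
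$$\Big\{(t,w):t>\sigma,\ w\in V_t,\ \int_\sigma^t\mu(V_s)\,ds\le\lambda\Big\},$$
where $V_s$ is computed from the $\{z_1,\dots,z_{i-1}\}$-run, for as long as that run is defined. This set depends only on $\pi'$ and $z_1,\dots,z_{i-1}$, and its $\nu$-measure is at most $\lambda$. Integrating over $z_j,\dots,z_1$ in turn, we see that the contributing sets with $j$ points have $\nu^*$-measure at most $\lambda^j$. Now sum over $0\le j\le M$. $\Box$

\vskip 3mm

\no{\bf Proof of Proposition \ref{key}.} Using (\ref{insert}), and then applying (\ref{mecke}) twice, we get
\begin{align*}
e^{-C\rho^{4d}}\,\PP[\Pi\in{\cal G}]&\le\EE\sum_{D\subset\Pi,\,|D|<\infty}\int f(D,I,\Pi\sem D)\,\nu^*(dI)\\
&=\EE\iint f(D,I,\Pi)\,\nu^*(dD)\,\nu^*(dI)\\
&=\EE\sum_{I\subset\Pi,\,|I|<\infty}\int f(D,I,\Pi\sem I)\,\nu^*(dD).
\end{align*}
By Lemma \ref{newfork}, the last sum vanishes unless $Q$ contains a $(k-M)$-fork of $T_{N+2M}$. By Lemma \ref{delete}, it is at most $(M+1)\lambda^M\le e^{C\rho^{4d}}$. This bounds $\PP[\Pi\in{\cal G}]$ by the second term in the proposition.

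The event that $Q$ meets $A_n$ belongs to ${\cal F}_\sigma$, and implies that $\sigma<\infty$. So by Lemma \ref{regular}, the configurations that are not regular contribute at most the first term. $\Box$

\section{Size of the Backbone}\label{proofs}
For large $x$, let $\rho(x)=\lfloor(\log x)^{1/(5d)}\rfloor$. If $\rho=\rho(x)$, then as $x\to\infty$,
\begin{equation}
\rho^{-1/3}\le C(\log x)^{-\alpha},\qquad M=x^{o(1)},\qquad e^{C\rho^{4d}}=x^{o(1)}.\label{choice}
\end{equation}

\subsection{Descendants in the finite tree}
{\bf Proof of Theorem \ref{main}.} We may assume that $j$ is large and $j\le n+1$. Let $S$ be the set of vertices with at least $j$ descendants in $T_n$. It contains the ancestors of its elements. Let
$$\rho=\rho(j),\qquad\ell=\lfloor j^{1/d}/2\rfloor,\qquad k=\lfloor\ell/(2\rho^d)\rfloor=j^{1/d-o(1)}.$$
A vertex that starts no $\ell$-path has fewer than $(2\ell)^d\le j$ descendants. So every vertex of $S$ starts an $\ell$-path in $T_n$.

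Suppose such a path starts in a box $Q$. It has at least $\ell-\rho^d$ vertices outside $Q$, and they form at most $\rho^d$ runs of consecutive vertices. One of these runs has at least $k$ vertices. Thus every vertex of $S\cap Q$ is an ancestor of a $k$-exit of $Q$ in $T_n$. The ancestors of one vertex form a chain. So if $S\cap Q$ is not a chain, then $Q$ has two $k$-exits in $T_n$.

At most $n+1$ boxes meet $A_n$. By Lemma \ref{forks}, $T_{n+2M}$ has at most $(n+2M+1)/(k-M)$ vertices that are $(k-M)$-forks. Summing Proposition \ref{key}, with $N=n$, over all boxes and using (\ref{choice}), we get
$$\EE Z(S)\le e^{-\rho}(n+1)+nj^{-1/d+o(1)}\le Ce^{-\rho}n.$$
From Corollary \ref{subtree},
$$\EE|S|\le 2C_0\rho^{-1/3}n+C\rho^de^{-\rho}n+2(n+1)\exp(-\rho^{-1/3}n)\le Cn(\log j)^{-\alpha}.\quad\Box$$

\subsection{The infinite cluster}
An $\infty$-path that starts in a box $Q$ has a last vertex in $Q$. So every vertex of $\BB\cap Q$ is an ancestor of an $\infty$-exit of $Q$. As above, this shows that
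\begin{equation}\mbox{if $\BB\cap Q$ is not a chain, then $Q$ has two $\infty$-exits in $T_\infty$.}\label{twoexits}\end{equation}

\no{\bf Proof of Theorem \ref{space}.} We may assume that $R$ is large. Let
$$\rho=\rho(R),\qquad\ell=\lfloor\sqrt R\rfloor,\qquad U=\Lambda_{R+\ell/2},\qquad{\bf m}=|A_\infty\cap\Lambda_{R+\ell}|.$$
Then $U^+\subset\Lambda_{R+\ell}$. Since $A_\infty$ is infinite and connected, ${\bf m}\ge R$.

The boxes that meet $U$ lie in $\Lambda_{R+3\ell/4}$. At most $\bf m$ of them meet $A_\infty$. By Lemma \ref{forks} with $k=\lfloor\ell/4\rfloor$, they contain at most ${\bf m}/\lfloor\ell/4\rfloor$ vertices that are $\infty$-forks. So (\ref{twoexits}) and Proposition \ref{key}, with $n=N=k=\infty$, give
\begin{equation}\EE Z(\BB\cap U)\le(e^{-\rho}+R^{-1/2+o(1)})\,\EE{\bf m}\le Ce^{-\rho}\,\EE{\bf m}.\label{ZU}\end{equation}

There is an integer $r\in[R,R+\ell/2]$ such that $\Lambda_r\sem\Lambda_{r-1}$ contains at most $2{\bf m}/\ell$ sites of $A_\infty$. Let $S=\BB\cap\Lambda_r$. The restriction of $T_\infty$ to $S$ is a forest, each of whose roots is $0$ or lies in $\Lambda_r\sem\Lambda_{r-1}$. So it has at most $3{\bf m}/\ell$ components.

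List each component in depth-first order, and join these lists in the order of birth of the roots. Suppose $x$ is an ancestor of $y$, and they lie in different components. Then the root of the component of $y$ is a descendant of $x$, and so it is born after the root of the component of $x$. Thus ancestors come before their descendants in the joined list. In particular, a box is ordered whenever $S$ meets it in a chain.

For each integer $m\ge R$, let ${\cal L}_s$ consist of the lists of length $s$ obtained by joining at most $3m/\ell$ depth-first lists of lattice trees in $U$. There are at most $2^s$ choices for the sizes of the trees, $(4R)^{3dm/\ell}$ choices for their roots, and $(2d)^{2s}$ choices for the depth-first walks. For large $R$ and $s\ge\rho^{-1/3}m$, the second factor is at most $2^s$. So $|{\cal L}_s|\le(4d)^{2s}$.

Apply Proposition \ref{lists} for every $m\ge R$, and use its conclusion for $m={\bf m}$. Outside an event of probability at most $\sum_{m\ge R}2\exp(-\rho^{-1/3}m)\le e^{-\sqrt R}$, we get
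$$|\BB\cap\Lambda_R|\le|S|\le C_0\rho^{-1/3}{\bf m}+2\rho^dZ(\BB\cap U).$$
On the exceptional event we use $|\BB\cap\Lambda_R|\le(2R+1)^d$. The theorem now follows from (\ref{choice}) and (\ref{ZU}) by taking expectations. $\Box$

\subsection{The planar case}
{\bf Proof of Theorem \ref{plane}.} Let $n$ be large, and let $r=\lceil n^{0.95}\rceil$. First apply Corollary \ref{subtree} with boxes of side $\lfloor n^{1/4}\rfloor$. The set of ancestors of a vertex is a chain, so its value of $Z$ is $0$. Thus with probability at least $1-2\exp(-n^{11/12})$, every vertex of $A_n$ has at most $Cn^{11/12}$ ancestors, and so $A_n\subset\Lambda_r$.

Now let $\rho=\rho(n)$. Let $Z'$ be the number of boxes that meet $\Lambda_r$, meet $A_n$, and have two $\infty$-exits in $T_\infty$. If $A_n\subset\Lambda_r$, then $Z(\BB\cap A_n)\le Z'$ by (\ref{twoexits}).

Every $\infty$-path that starts in $\Lambda_{r+\rho+1}$ meets $\Lambda_{r+\rho+1}\sem\Lambda_{r+\rho}$. Since $d=2$, this set has at most $Cr$ sites. So by Lemma \ref{forks}, $\Lambda_{r+\rho}$ contains at most $Cr$ vertices that are $\infty$-forks. Proposition \ref{key}, with $N=k=\infty$, then gives
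$$\EE Z'\le e^{-\rho}(n+1)+n^{0.95+o(1)}\le Ce^{-\rho}n.$$
By Markov's inequality, $2\rho^2Z'\le\rho^{-1/3}n$ with probability at least $1-C\rho^3e^{-\rho}$. Applying Corollary \ref{subtree} to $S=\BB\cap A_n$, we conclude that
$$\PP\big[\,|\BB\cap A_n|>(2C_0+1)\rho^{-1/3}n\,\big]\le C\rho^3e^{-\rho}.$$
For $n=2^i$, $\rho$ is of order $i^{1/10}$, so the right side is summable in $i$. The theorem follows from the Borel--Cantelli lemma, since $|\BB\cap A_n|$ is increasing in $n$. $\Box$

\subsection{Local limits and density}
The degrees of $T_n$ are at most $2d$. So $T_n$, seen from a uniformly chosen vertex, has subsequential limits in distribution for the local topology of \cite{BS}.

\begin{Corollary} For $d\ge 2$, every such limit is almost surely a tree with exactly one end.
\end{Corollary}
{\bf Proof.} Passing to a further subsequence, we may keep track of the orientation of the edges. The seed is far from a uniform vertex with high probability. So in the limit every vertex has a parent.

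By Theorem \ref{main}, the probability that some vertex within tree distance $r$ of the chosen vertex has at least $j$ descendants is at most $C(2r+1)^d(\log j)^{-\alpha}$. This is a local event, so the bound passes to the limit. Letting $j\to\infty$, we see that every vertex of the limit has finitely many descendants. A simple path that steps from a parent to a child can only descend afterwards. So the only infinite simple path from a vertex is its line of ancestors. $\Box$

\begin{Corollary} For $d\ge 2$, the ratio $\EE|\BB\cap\Lambda_R|/\EE|A_\infty\cap\Lambda_R|$ tends to $0$ as $R\to\infty$ along a set of integers of density one.
\end{Corollary}
{\bf Proof.} The function $g(R)=\EE|A_\infty\cap\Lambda_R|$ is increasing, and $1\le g(R)\le(2R+1)^d$. Call $R$ bad if $g(R+\sqrt R)>2g(R)$. A set of bad integers in $[X,2X]$ with mutual distances at least $\sqrt{2X}$ has at most $C\log X$ elements, since $g$ doubles at each of them. So $[X,2X]$ contains at most $C\sqrt X\log X$ bad integers. For the other $R$, apply Theorem \ref{space}. $\Box$

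\vskip 3mm

\no{\bf Remarks.} (i) We expect the true decay in (\ref{intro}) to be a power of $j$. The logarithm comes from the factor $e^{C\rho^{4d}}$ in Proposition \ref{key}.

\no(ii) The theorems compare the backbone with the cluster itself. They neither assume nor prove that the cluster has density zero in $\Z^d$. For $d\ge 3$ we do not know whether $|\BB\cap A_n|=o(n)$.

\no(iii) Lemma \ref{history} uses the fact that a walk may pass next to the cluster without sticking. So the proof does not cover the site version of DLA, in which a walk stops as soon as it is adjacent to the cluster, and a rule for choosing parents has to be added.

\begin{thebibliography}{99}
\bibitem{Amir} G.~Amir. One-dimensional long-range diffusion-limited aggregation III -- The limit aggregate. arXiv:0911.0122.
\bibitem{AP} T.~Antunovi\'c and E.~B.~Procaccia. Stationary Eden model on groups. arXiv:1410.4944.
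\bibitem{BPP} M.~T.~Barlow, R.~Pemantle and E.~A.~Perkins. Diffusion-limited aggregation on a tree. {\it Probab.\ Theory Related Fields}, 107:1--60, 1997.
\bibitem{BS} I.~Benjamini and O.~Schramm. Recurrence of distributional limits of finite planar graphs. {\it Electron.\ J.\ Probab.}, 6, no.\ 23, 2001.
\bibitem{BPT} N.~Berger, E.~B.~Procaccia and A.~Turner. Growth of stationary Hastings--Levitov. {\it Ann.\ Appl.\ Probab.}, 32, 2022. arXiv:2008.05792.
\bibitem{Br} P.~Br\'emaud. {\it Point Processes and Queues: Martingale Dynamics}. Springer, 1981.
\bibitem{BK} R.~M.~Burton and M.~Keane. Density and uniqueness in percolation. {\it Comm.\ Math.\ Phys.}, 121:501--505, 1989.
\bibitem{DJ} A.~Dembo and M.~Junge. Diffusion-limited aggregation: Boundary, vacancies and shape exclusion. arXiv:2610.37625.
\bibitem{EW} D.~Eberz-Wagner. {\it Discrete Growth Models}. Ph.D.\ thesis, University of Washington, 1999.
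\bibitem{K1} H.~Kesten. How long are the arms in DLA? {\it J.\ Phys.\ A}, 20:L29--L33, 1987.
\bibitem{K2} H.~Kesten. Hitting probabilities of random walks on $\Z^d$. {\it Stochastic Process.\ Appl.}, 25:165--184, 1987.
\bibitem{LP} G.~Last and M.~Penrose. {\it Lectures on the Poisson Process}. Cambridge University Press, 2017.
\bibitem{LL} G.~F.~Lawler and V.~Limic. {\it Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{LN} C.~Licea and C.~M.~Newman. Geodesics in two-dimensional first-passage percolation. {\it Ann.\ Probab.}, 24:399--410, 1996.
\bibitem{MPZ} Y.~Mu, E.~B.~Procaccia and Y.~Zhang. Scaling limit of DLA on a long line segment. arXiv:1912.02370.
\bibitem{SHOS} S.~Schwarzer, S.~Havlin, P.~Ossadnik and H.~E.~Stanley. Number of branches in diffusion-limited aggregates: The skeleton. arXiv:cond-mat/9505065.
\bibitem{Sz} A.-S.~Sznitman. Vacant set of random interlacements and percolation. {\it Ann.\ of Math.}, 171:2039--2087, 2010.
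\bibitem{WS} T.~A.~Witten and L.~M.~Sander. Diffusion-limited aggregation, a kinetic critical phenomenon. {\it Phys.\ Rev.\ Lett.}, 47:1400--1403, 1981.
\end{thebibliography}

\end{document}
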